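# Calderón's problem below one derivative: dimension-free uniqueness by conformal averaging

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ and $p>2$, the Dirichlet-to-Neumann map determines uniformly elliptic scalar conductivities in $W^{s,p}$ for $s>s_*(p)$, where $s_*(p)<1$ is explicit and independent of $n$. In particular, $s-1/p>7/10$ suffices. The best previously proved condition below one derivative was $s-n/p>\sqrt3-1$. The main new tool is a Schatten-class estimate averaged over Möbius transformations.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded Lipschitz domain. A *conductivity* is a real function $\gamma$ bounded above and below by positive constants. Let $\Lambda_\gamma$ be the Dirichlet-to-Neumann map of $\operatorname{div}(\gamma\nabla u)=0$. We write $W^{s,\infty}=C^{0,s}(\overline\Omega)$.

**Known results.** After Sylvester–Uhlmann [SU], uniqueness was proved for $C^1$ conductivities by Haberman–Tataru [HT] and for Lipschitz conductivities by Caro–Rogers [CR]. Beyond that:

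- Haberman [H] treated $W^{1,n}$ for $n=3,4$. Chen, Jiang, Liu and Tao [CJLT1] treated $W^{1,n}$ for all $n\ge4$.
- M. Liu [L] treated $C^{0,s}$ for $n=3$ and $s>0.8146\ldots$.
- The best results are in [CJLT2]: uniqueness holds in $W^{1,2}$, and in $W^{s,p}$ when $s-n/p>\sqrt3-1=0.732\ldots$. Remark 1.4 there announces $s-3/p>11/16$ for $n=3$, without proof.
- Uniqueness fails in $L^\infty$ for $n=3$ [O], and in $W^{s,p}$ for $sp<1/2$ [CJLT2].

**Theorem.** *Let $n\ge3$, $2<p\le\infty$ and $s_*(p)<s<1$, where*
$$s_*(p)=\begin{cases}1-\dfrac{(p-2)^2}{p(3p-2)},&2<p\le4,\\[2mm] \dfrac7{10}+\dfrac1p-\dfrac4{5p^2},&4\le p\le\infty.\end{cases}$$
*If $\gamma_1,\gamma_2\in W^{s,p}(\Omega)$ are conductivities and $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.*

For example, $s_*(3)=20/21$, $s_*(4)=9/10$, $s_*(8)=13/16$ and $s_*(\infty)=7/10$.

**What is new.**

1. The Hölder exponent drops from $\sqrt3-1$ to $7/10$ in every dimension.
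2. The loss $n/p$ is replaced by at most $1/p$.
3. Uniqueness holds below one derivative for every $p>2$, including for discontinuous conductivities. Previously $s<1$ required $p>(2+\sqrt3)n$, which forces continuity.

The theorem strictly contains the $W^{1,n}$ theorems of [H, CJLT1] and the fractional uniqueness theorems of [L, CJLT2]. It does not reprove the endpoint $W^{1,2}$. For $n=3$ and $p$ larger than about $160$, the announced bound would be stronger. We do not claim that $s_*$ is sharp.

**Method and credit.** We construct solutions on subspaces of small codimension, as in [CJLT1]. We smooth before the Liouville transformation [PPU] and average over directions and radii [HT]. The plan of improving the regularity of $\log(\gamma_1/\gamma_2)$ until an energy identity applies comes from [L, CJLT2]. Averaging the quadratic Born term comes from [L].

There are two new steps. A commutator shows that the high-frequency part of the linearized data has almost low rank (Proposition 4). An estimate averaged over Möbius maps (Proposition 5), in the spirit of Carleson–Sjölin [CS], then turns low rank into spatial sparsity.

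## 2. Reductions

By embedding, we may assume that $p<\infty$ and that $s$ is as close to $s_*(p)$ as we like. Put
$$q=\min(p,4),\qquad \varsigma=\frac{2ps}{p+2}-1,\qquad \beta_*=s+(1-2/p)\varsigma .$$
The hypothesis $s>s_*(p)$ is equivalent to
$$(1-1/p-1/q)\,\varsigma>1-s.\tag{1}$$
Since $(1-2/p)/(1-1/p-1/q)\in[1,4/3]$, we may assume $1<\beta_*<1+(1-s)/2$. Also $\varsigma>1-s$, $s>7/10$ and $sq>2$.

For a large parameter $T$, set
$$N=T^{n-2},\quad \epsilon=T^{-s},\quad \alpha=\epsilon^{(p-2)/(p+2)},\quad \sigma=T\epsilon\alpha=T^{-\varsigma}.$$
Then
$$(\epsilon/\alpha)^p=\sigma^2T^{-2},\qquad T^{-\beta_*}=\epsilon\sigma^{1-2/p},\qquad \epsilon\alpha\le\sigma^{1/2}T^{-\beta_*}.\tag{2}$$
We write $a\lessapprox b$ if $a\le C_\nu T^\nu b$ for every $\nu>0$. Littlewood–Paley pieces are denoted $f_\lambda$, and $\hat f(k)=(2\pi)^{-n}\int fe^{-ik\cdot x}dx$.

For conductivities in $W^{s,p}$ with $s>1/p$, the map $\Lambda_\gamma$ determines the trace of $\gamma$ [PV, Theorem 1.1(A)]. Hence the zero extension of $\log(\gamma_1/\gamma_2)$ lies in $W^{s,p}(\mathbb R^n)$ [G, §§1.4–1.5]. So the functions $\frac12\log\gamma_j$ have bounded, compactly supported extensions $h_j\in W^{s,p}(\mathbb R^n)$ that agree outside $\Omega$. Put $g=h_1-h_2$. We use the data only through Alessandrini's identity
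$$\int(e^{2h_1}-e^{2h_2})\nabla u_1\cdot\nabla u_2=0\quad\text{if }u_j\in H^1_{\rm loc}(\mathbb R^n),\ \operatorname{div}(e^{2h_j}\nabla u_j)=0.\tag{3}$$

Let $B_0$ be a ball containing $\overline\Omega$ and the supports, and let $\chi_0\in C_c^\infty(2B_0)$ equal $1$ on $B_0$. For $|v|\le v_0$ small, put
$$\kappa_v(x)=\frac{x-|x|^2v}{1-2v\cdot x+|v|^2|x|^2},\qquad h_{j,v}=\Big(h_j+\tfrac{2-n}2\chi_0\log\|D\kappa_v\|\Big)\circ\kappa_v^{-1}.$$
The map $\kappa_v$ is conformal, and Alessandrini's identity holds for all solutions in $\Omega$. So $(h_{1,v},h_{2,v})$ also satisfies (3), and its difference is $g\circ\kappa_v^{-1}$. Sections 3–6 apply to these pairs uniformly in $v$.

## 3. Averaged estimates for kernels

Let $\mathbb E$ be the mean over $A\in\mathbb R^n$ with $T\le|A|\le2T$. For a family $X=X_A$ of compact operators with singular values $s_j(X)$, put
$$\mu_t(X)=\inf\{a:\mathbb E\,\#\{j:s_j(X)>a\}\le tN\},$$
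$$\|X\|_{(r)}^r=\frac1N\mathbb E\sum_js_j(X)^r=\int_0^\infty\mu_t(X)^r\,dt.$$
These norms satisfy Hölder's inequality. Moreover $\mu_t(X)\le t^{-1/2}\|X\|_{(2)}$, and
$$\mu_{t+t'}(X+Y)\le\mu_t(X)+\mu_{t'}(Y),\qquad \mu_{t+t'}(XY)\le\mu_t(X)\mu_{t'}(Y).$$

Write $\zeta=A+i\xi$. The operator $-T^{-1}(\nabla+A)^2$ has symbol $d=-\zeta\cdot\zeta/T$, which vanishes on the sphere $\Sigma=\{\xi\perp A:|\xi|=|A|\}$. Let $\mathcal E$ map $f\in L^2(\Sigma)$ to the function with Fourier transform $f\,dS$.

We describe an operator by its Fourier kernel $X(k,\zeta)$, with input frequency $\xi$ and output frequency $\xi'=\xi+k$. A prime on a symbol denotes its value at $\zeta'=\zeta+ik$. Kernels are estimated only for $\xi,\xi'\in\mathsf B=\{|\xi|\le RT\}$, where $R$ is a large constant fixed in Section 4. Let $\partial$ be any of the derivations $X\mapsto[D_j/T,X]$. It multiplies the kernel by $k_j/T$.

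For $1\le M\le T^{(1+s)/2}$, define the multipliers
$$\Gamma=\Gamma_M=(M+|d|)^{-1},\qquad P=\big(|d|(1+|d|)\big)^{-1/2}\mathbf 1_{|d|\le2M}.$$
Let $P^+$ denote any multiplier with $|P^+|\lesssim(1+|d|)P$. Let $S,S_1,S_2$ denote either $\mathcal E$ or $P$. We write

- $[X]_M\lessapprox a$ if $\|\Gamma Y\Gamma\|_{(2)}\lessapprox a$ for every derivative $Y=\nabla_k^i(M\nabla_\zeta)^jX$;
- $\|X\|_M\lesssim a$ if every such $Y$ has operator norm $\lesssim a$ on $L^2(\mathsf B)$, uniformly in $A$.

Here $\nabla_\zeta$ is the real gradient, and constants may depend on $i,j$. On compositions, $\nabla_\zeta$ obeys Leibniz's rule, while $\nabla_k$ multiplies the leftmost factor by $-ix$.

In a ball of radius $M\le T$ in the $\zeta$-range, the relative measures of sublevel sets satisfy
$$\{|d|\le u\}:\ \lesssim\frac{u^2}{M^2},\qquad \{|d|\le u,\ |d'-d|\le u_1\}:\ \lesssim\frac{u^2}{M^2}\Big(\frac{u_1T}{M|k|}\Big)^2.\tag{4}$$
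Indeed, $d'-d=(|k|^2-2ik\cdot\zeta)/T$ is complex affine. If $u\gtrsim M$, the condition on $d$ can be dropped. Otherwise $\zeta$ is nearly null, so it makes an angle $\gtrsim1$ with $\mathbb Ck$, and $d$ has gradient $\gtrsim1$ along each complex hyperplane $k\cdot\zeta=\text{const}$. The roles of $d$ and $d'$ can be exchanged.

Taking $M=T$ in (4) and summing dyadically gives, for every $\Gamma$,
$$\mathbb E\int\Gamma^2d\xi\lessapprox N,\qquad \mathbb E\int\frac{\Gamma^2+\Gamma'^2}{(1+|d'-d|)^2}\,d\xi\lessapprox\frac N{\langle k\rangle^2}.\tag{5}$$
Likewise $\mathbb E\int P^2\lessapprox N$. So if all columns of $X$ are $O(a)$ in $L^2$, then $\|XS\|_{(2)}\lessapprox a$ and $\|\Gamma X\Gamma\|_{(2)}\lessapprox a/M$. The corresponding statement holds for rows.

**Lemma 1.** *Suppose $[X]_M\lessapprox a$. Then:*

(a) $\|\Gamma XS\|_{(2)}+\|S^*X\Gamma\|_{(2)}+\|S_1^*(\partial X)S_2\|_{(2)}\lessapprox a$;

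(b) $\|P^+XS\|_{(2)}+\|S^*XP^+\|_{(2)}\lessapprox Ma$;

(c) $[\partial X]_{M_0}\lessapprox a$ *whenever* $1\le M_0\lesssim M$.

*Proof.* By Sobolev's inequality, $|X(k,\zeta)|^2$ is bounded by finitely many means of $|\nabla_k^i(M\nabla_\zeta)^jX|^2$ over the window $\{|\tilde k-k|\le1,\ |\tilde\zeta-\zeta|\le M\}$, intersected with the parameter range. We use this only when $\xi$ or $\xi'$ is near $\Sigma$, so the rescaled intersection satisfies a uniform cone condition. On a window, $\Gamma$ and $\Gamma'$ are comparable to constants.

Let $0<u,u_1\lesssim M$. Near $\Sigma$, the map $k\mapsto d'$ is a uniform submersion to $\mathbb C$. Together with (4), this shows that the fraction of a window where $|d|\le u$ and $|d'|\le u_1$ is
$$\lesssim \frac{u^2u_1^2}{M^4}\min\Big\{\frac{M^2}{(1+u+u_1)^2},\frac{T^2}{|k|^2}\Big\}.$$
Put $\Theta_u=u^{-1}\mathbf 1_{|d|\le u}$. Fubini's theorem, this bound and (4) give
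$$\|\Theta_{u_1}X\Theta_u\|_{(2)}\lessapprox\frac{Ma}{1+u+u_1},$$
$$\|\Theta_{u_1}(\partial X)\Theta_u\|_{(2)}+\|\Gamma X\Theta_u\|_{(2)}+\|\Theta_uX\Gamma\|_{(2)}\lessapprox a.$$
The measure $dS$ is comparable to $\lim_{u\to0}\Theta_u^2\,d\xi$. With sums over dyadic $u\lesssim M$, we have $P^2\lesssim\sum\min(u,1)\Theta_u^2$ and $\Gamma_{M_0}^2\lesssim\Gamma_M^2+\sum_{u\ge1}\Theta_u^2$. The claims follow. ∎

We need two more facts about $\Sigma$.

First, suppose all derivatives of a kernel on $\Sigma\times\Sigma$ are $O(T^C)$, with $C$ fixed. Expansion in spherical harmonics gives $\mu_t\lesssim_LT^{C_1}t^{-L}$ for every $L$. This applies to $\mathcal E^*X\mathcal E$ for the kernels used below, so the range $t\ge T^\nu$ is always negligible.

Second, under $N^{-1}\mathbb E\,dS(\xi)dS(\xi')$ the vector $k$ has density $|k|^{-2}\mathfrak w(k/T)$, where
$$\mathfrak w(k/T)=c_n\,\mathbb E\,(|A|/T)^{n-2}\big(1-|k|^2/4|A|^2\big)_+^{(n-4)/2}.\tag{6}$$
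This follows from rotation invariance and the law of the angle between two points of $\Sigma$, as in [CJLT1, §4.2]. The function (6) is smooth and positive for $|k|<2T$.

## 4. The effective potential

We drop the index $j$ when possible. Let $H=h*\varphi_{1/T}$, where $\varphi\in C_c^\infty$ is an even mollifier. Put
$$\rho^\circ=e^{2(h-H)}-1,\qquad b^\circ=(1+\rho^\circ)\nabla H/T,\qquad c^\circ=b^\circ\cdot\nabla H/T.$$
To any triple $(\rho,b,c)$ associate
$$\mathsf m=\begin{pmatrix}c&-b^{\top}\\-b&\rho I\end{pmatrix},\qquad V[\rho,b,c]=T\mathcal J^\dagger\mathsf m\mathcal J.$$
Here $\mathcal J$ is the column multiplier $(1,\zeta/T)$, and $\mathcal J^\dagger$ is the row multiplier $(1,-\zeta/T)$. The kernel of $V[\rho,b,c]$ is
$$-\hat\rho\,\frac{\zeta\cdot\zeta'}T+ik\cdot\hat b+T\hat c=\tfrac12\hat\rho\,\Big(d+d'-\frac{|k|^2}T\Big)+ik\cdot\hat b+T\hat c.\tag{7}$$
We have $\Gamma\Gamma'(1+|d|+|d'|)\lesssim\Gamma+\Gamma'$. So for coefficients supported in a fixed ball, (5) and (4) give
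$$\begin{aligned}[V[\rho,b,c]]_M&\lessapprox\|\rho\|_2+\|b\|_2+\tfrac TM\|c\|_2,\\ \|S_1^*V[\rho,b,0]S_2\|_{(2)}&\lessapprox\|\rho\|_2+\|b\|_2.\end{aligned}\tag{8}$$

The substitutions $u_1=e^{A\cdot x-H_1}f_1$ and $u_2=e^{-A\cdot x-H_2}\bar f_2$ turn the conductivity equations into $(d+V_1^\circ)f_1=0$ and $(d+V_2^\circ)^*f_2=0$. By Green's formula, both (3) and $T\langle(V_1^\circ-V_2^\circ)f_1,f_2\rangle$ equal the Wronskian of $u_1,u_2$ over a large sphere. Therefore
$$\langle(V_1^\circ-V_2^\circ)f_1,f_2\rangle=0.\tag{9}$$

**Removing bad cubes.** Tile $\mathbb R^n$ by cubes $I$ of side $1/T$. Call $I$ *bad* if, for $j=1$ or $2$,
$$\sup_I|\nabla H_j|>T\alpha\quad\text{or}\quad |I|^{-1}\int_I|h_j-H_j|^2>\alpha^2.$$
Let $U$ be the union of the bad cubes. Since $\|h(\cdot+y)-h\|_p\lesssim|y|^s$, Chebyshev's inequality gives $|U|\lesssim(\epsilon/\alpha)^p$. By (2), there are $O(\sigma^2N)$ bad cubes.

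From now on $(\rho,b,c)=\mathbf 1_{U^c}(\rho^\circ,b^\circ,c^\circ)$, with associated $\mathsf m$ and $V$. Let $\mathsf m^{\rm lin}$ and $V^{\rm lin}$ correspond to $(2(h-H),\nabla H/T,0)$. Hölder's inequality gives
$$\|f_1f_2\|_2\lesssim\epsilon^{q/2}\le\epsilon\alpha\quad\text{if }\|f_1\|_\infty\lesssim1\text{ and }\|f_1\|_q+\|f_2\|_q\lesssim\epsilon.\tag{10}$$
Also $\epsilon|U|^{1/2-1/p}\lesssim\epsilon\alpha^2$. Hence
$$\|\mathsf m\|_\infty\lesssim1,\quad\|\mathsf m\|_p\lesssim\epsilon,\quad\|\mathsf m-\mathsf m^{\rm lin}\|_2\lesssim\epsilon\alpha,\quad\|c\|_\infty\lesssim\alpha^2,\quad\|\mathsf m\mathbf 1_{\mathsf B}(D)\|\lesssim\alpha.\tag{11}$$
The last bound uses $\sum_I|I|\sup_I|f|^2\lesssim\|f\|_2^2$ for $f$ with spectrum in $\mathsf B$.

**Removing high frequencies.** By ellipticity,
$$\operatorname{Re}\langle(d+V)f,f\rangle\ge c_0T^{-1}\|\nabla f\|_2^2-C_0T\|f\|_2^2,$$
and the same holds with $V^\circ$ or $0$ in place of $V$. Choose $R$ large, and choose $0\le\psi_0\in C_c^\infty(\{|\xi|<R\})$ equal to $1$ for $|\xi|\le R/2$. Put
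$$G_\infty=(d+2C_0T\psi_0(\xi/T))^{-1},\qquad\mathcal G=T\mathcal JG_\infty\mathcal J^\dagger,\qquad\omega=1-dG_\infty .$$
The multiplier $\omega$ is smooth at scale $T$ and supported in $\mathsf B$. The multipliers $(T\nabla_\zeta)^j\mathcal G$ are uniformly bounded on $L^2$ and $L^q$ by Mikhlin's theorem. Since $G_\infty^{-1}+V$ is coercive, the operator
$$\mathsf R=(1+\mathcal G\mathsf m)^{-1}=1-T\mathcal J(G_\infty^{-1}+V)^{-1}\mathcal J^\dagger\mathsf m$$
is uniformly bounded on $L^2$.

Define $W=T\mathcal J^\dagger\mathsf m\mathsf R\mathcal J$, so that $W=V-VG_\infty W$. Define $W^\circ$ in the same way from $\mathsf m^\circ$. Then $W=V-W^{(2)}$ and $W^{(2)}=VG_\infty V-W^{(3)}$, where
$$W^{(2)}=T\mathcal J^\dagger\mathsf m\mathsf R\mathcal G\mathsf m\mathcal J,\qquad W^{(3)}=T\mathcal J^\dagger\mathsf m\mathsf R\mathcal G(\mathsf m\mathcal G\mathsf m)\mathcal J .$$

**Lemma 2.** *Let $M\ge T\alpha$.*

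(a) *We have $\|W\|_M\lesssim T\alpha$, $\|W^{(2)}\|_M\lesssim T\alpha^2$ and $[W]_M\lessapprox\epsilon$.*

(b) *The rows and columns of $W^{(2)}$ are $O(T\alpha\epsilon)$ in $L^2$, and the columns of $W^{(3)}$ are $O(T\alpha^2\epsilon)$. The same holds after applying $\nabla_k^i(M\nabla_\zeta)^j$. Also $\|S_1^*W^{(3)}S_2\|_{(1)}\lessapprox T\epsilon^2\alpha$.*

(c) *For any $\nu,L>0$, the kernel $W^\circ-W$ is the sum of a kernel of rank $O(T^\nu\sigma^2N)$ and a kernel bounded by $O(T^{-L})$.*

*Proof.* Let $e_\xi=e^{ix\cdot\xi}$. By (11), an outer factor $\mathsf m$ restricted to $\mathsf B$ has norm $O(\alpha)$, and $\|\mathsf m\mathcal Je_\xi\|_2\lesssim\epsilon$. By (10), $\|\mathsf m\mathcal G\mathsf m\mathcal Je_\xi\|_2\lesssim\epsilon\alpha$. Derivatives only differentiate multipliers that are smooth at scale $T$, or multiply the leftmost $\mathsf m$ by $x$. With (8), this proves (a) and (b).

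For (c), use the identity
$$\mathsf m^\circ\mathsf R^\circ-\mathsf m\mathsf R=(1+\mathsf m^\circ\mathcal G)^{-1}\mathsf m^\circ\mathbf 1_U\mathsf R.$$
Let $I$ be a bad cube with centre $x_I$. Conjugation by $e_\xi$ translates the symbol of $\mathcal G$. So the $L^2$-valued function $\mathbf 1_Ie^{-ix_I\cdot\xi}\,\mathsf R\mathcal Je_\xi$ has bounded derivatives of every order in $\xi/T$. Cut it off outside $2\mathsf B$, expand it in a Fourier series in $\xi/T$, and keep $T^\nu$ terms. Summing over the bad cubes proves (c). ∎

## 5. The data give an operator of almost low rank

Fix a small $\nu>0$. Let $T^{1+\nu}\alpha\le M\le T^s$, and put $\theta=T\alpha/M\le T^{-\nu}$. Let $\chi\in C_c^\infty(\{z\in\mathbb C:|z|<2\})$ equal $1$ for $|z|\le1$. Split
$$G_0:=\omega/d=G_{\rm near}+G_{\rm far},\qquad G_{\rm near}=\chi(d/M)G_0=PP^+.$$
Then $|(M\nabla_\zeta)^jG_{\rm far}|\lesssim\Gamma$. Consequently, if $[X]_M\lessapprox a$ and $\|Y\|_M\lesssim T\alpha$, then
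$$[XG_{\rm far}Y]_M+[YG_{\rm far}X]_M\lessapprox\theta a.\tag{12}$$
The series $\widetilde W=\sum_{l\ge0}W(-G_{\rm far}W)^l$ converges. It satisfies $\|\widetilde W\|_M\lesssim T\alpha$ and $[\widetilde W]_M\lessapprox\epsilon$.

Let $\mathcal B$ be any continuous kernel bounded by a fixed power of $T$. Put
$$E=W_1-W_2-[d,\mathcal B]+\mathcal B\omega W_1-W_2\omega\mathcal B,\qquad\widetilde E=(1-\widetilde W_2G_{\rm far})E(1-G_{\rm far}\widetilde W_1),$$
$$\mathcal D=\sum_{0\le l,m\le L}\mathcal E^*(-\widetilde W_2G_{\rm near})^l\,\widetilde E\,(-G_{\rm near}\widetilde W_1)^m\mathcal E.$$

**Lemma 3.** *If $L=L(\nu)$ is large, then $\mu_t(\mathcal D)\le T^{-10}$ for $t\ge T^{3\nu}(M\epsilon)^2$ and large $T$.*

*Proof.* Let $\mathcal H$ be the Hilbert space of functions with Fourier transform $a\,dS+|d|^{-1/2}z\,d\xi$, where $a\in L^2(\Sigma)$ and $z\in L^2(\mathsf B)$. These transforms are finite measures. A bounded kernel $X$ defines a form on $\mathcal H$ and an operator $G_0X$ on $\mathcal H$, both of norm at most $T^C\sup|X|$.

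Suppose that
$$(1+G_0W_1^\circ)\phi_1=\mathcal Ea_1,\qquad(1+G_0^*W_2^{\circ*})\phi_2=\mathcal Ea_2.\tag{13}$$
Put $y_1=W_1^\circ\phi_1$ and $f_1=\phi_1-G_\infty y_1\in H^1_{\rm loc}$. Then $V_1^\circ f_1=y_1$ and $df_1=-y_1$, so $f_1$ is an exact solution. Define $y_2$ and $f_2$ in the same way, using adjoints. Then (9) becomes
$$0=\langle y_1,f_2\rangle-\langle f_1,y_2\rangle=\langle(W_1^\circ-W_2^\circ)\phi_1,\phi_2\rangle.$$
Also $d\phi_1=-\omega y_1$ and $\bar d\phi_2=-\bar\omega y_2$, so
$$\langle[d,\mathcal B]\phi_1,\phi_2\rangle=\langle(\mathcal B\omega W_1^\circ-W_2^\circ\omega\mathcal B)\phi_1,\phi_2\rangle .$$
Hence $\langle E^\circ\phi_1,\phi_2\rangle=0$, where $E^\circ$ is $E$ with $W_j^\circ$ in place of $W_j$.

Put $\mathcal K_1=P^+\widetilde W_1P$ and $\mathcal K_2=P\widetilde W_2P^+$. Obtain $\mathcal K_j^\flat$ by deleting the singular values larger than $T^{-\nu}$. Let $r(A)$ be the number of deleted values plus $T^\nu\sigma^2N$. By Lemma 1(b), $\mathbb E\,r\lessapprox T^{2\nu}(M\epsilon)^2N$.

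We have $1+G_0W_1=(1+G_{\rm near}\widetilde W_1)(1+G_{\rm far}W_1)$. Modulo rank $O(r)$, this has the right inverse
$$\mathcal R=(1-G_{\rm far}\widetilde W_1)\big(1-P(1+\mathcal K_1^\flat)^{-1}P^+\widetilde W_1\big),\qquad\|\mathcal R\|\le T^C.$$
By Lemma 2(c) and a Neumann series, $1+G_0W_1^\circ$ has a right inverse modulo rank $O(r)$ that differs from $\mathcal R$ by an arbitrarily high power of $1/T$. Applying it to $\mathcal Ea_1$ solves (13) for all $a_1$ in a subspace of codimension $O(r)$. The same argument applies to $a_2$.

The resulting form $\langle E^\circ\phi_1,\phi_2\rangle$ in $(a_1,a_2)$ vanishes on the product of these subspaces, so it has rank $O(r)$. Now replace $E^\circ$ by $E$, truncate the Neumann series for $(1+\mathcal K_j^\flat)^{-1}$ after $L$ terms, and replace $\mathcal K_j^\flat$ by $\mathcal K_j$. This produces $\mathcal D$, up to an operator of rank $O(r)$ and an operator of norm at most $T^{-10}$. ∎

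## 6. The commutator estimate

Let $Q=\mathcal E^*(V_1-V_2)\mathcal E$. By (7), its kernel is $\hat F(k)/T$, where
$$F=\tfrac12\Delta(\rho_1-\rho_2)+T\operatorname{div}(b_1-b_2)+T^2(c_1-c_2).\tag{14}$$

**Proposition 4.** *Suppose $g\in H^\beta$, where either $0\le\beta\le1$, or $p>4$ and $1<\beta<\beta_*$. Then $\|\partial Q\|_{(4/3)}\lessapprox\sigma^{1/2}T^{-\beta}$.*

*Proof.* Put $\delta=T^{-\beta}$ and $\tilde g=H_1-H_2$. By (2), $\epsilon\alpha\le\delta$. Also $\|g-\tilde g\|_2\lesssim\delta$.

*Step 1: splitting the difference.* We write $V_1-V_2=V[\rho_*,b_*,c_*]+f/T$, with compactly supported coefficients satisfying
$$\|\rho_*\|_2+\|b_*\|_2\lesssim\delta,\quad\|c_*\|_2\lesssim\alpha\delta,\quad\|f\|_{H^{\beta-2}}\lesssim1,\quad\|f\|_2\lesssim T^2\delta.\tag{15}$$
For $\beta\le1$, take $f=0$ and use $\|\nabla\tilde g\|_2\lesssim T\delta$.

Let $\beta>1$. Take $\rho_*=\rho_1-\rho_2$ and $b_*=b_1-b_2-\nabla\tilde g/T$; the latter is $O(\epsilon\alpha)$ in $L^2$ by (11). Since $p>4$, the bound on $|U|$ gives $\|c_j-T^{-2}|\nabla H_j|^2\|_2\lesssim\epsilon\alpha^2$. It remains to split $\Delta\tilde g+\nabla\tilde g\cdot\nabla(H_1+H_2)$. Use the paraproduct decomposition, followed by a spatial cutoff.

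Put $\Delta\tilde g$ and the high–low products into $f$. At frequency $\lambda$, these products are $O(\lambda^{2-2s}\langle\lambda/T\rangle^{-10})$ in $L^2$, by the $L^4$ bounds on the factors. This suffices because $2s>\beta$.

Put the high–high products into $T^2c_*$. Interpolation between $L^2$ and $L^p$ gives $\|g_\lambda\|_{2p/(p-2)}\lesssim\lambda^{-\beta+2\varsigma/p}$. Since $\beta<2-s$, these products sum to $O(T^2\epsilon\delta\sigma^{-2/p})$ in $L^2$. By (2), $\epsilon\sigma^{-2/p}\le\alpha$. This proves (15).

*Step 2: a normal form.* If $\beta\le1$, take $\mathcal B=0$. Otherwise, for dyadic $1\le\lambda\lesssim T$, put $M_\lambda^\pm=M(T/\lambda)^{\pm(\beta-1)}$. These numbers lie between $1$ and $T^{(1+s)/2}$. Let $\mathcal B=\sum\mathcal B_\lambda$, where
$$\mathcal B_\lambda(k,\zeta)=\frac{\hat f_\lambda(k)}T\cdot\frac{1-\chi((d'-d)/M_\lambda^-)}{d'-d}.$$
By (5),
$$\|\Gamma_1\mathcal B_\lambda\|_{(2)}+\|\mathcal B_\lambda\Gamma_1\|_{(2)}\lessapprox\lambda^{1-\beta}/T.\tag{16}$$
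We have $|\nabla_\zeta(d'-d)|\lesssim\lambda/T\lesssim M_\lambda^-/M_\lambda^+$. So (16) persists under $\nabla_k$ and $M_\lambda^+\nabla_\zeta$.

Put $E_0=V_1-V_2-[d,\mathcal B]$. Then $Q=\mathcal E^*E_0\mathcal E$. What remains of $f_\lambda/T$ in $E_0$ has kernel $T^{-1}\hat f_\lambda\,\chi((d'-d)/M_\lambda^-)$. By (5), its $[\,\cdot\,]_M$ size is $\lessapprox(M_\lambda^-/M)\lambda^{1-\beta}/T=\delta$. With (8), this gives $[E_0]_M\lessapprox\delta$.

*Step 3: we show $[E-E_0]_M\lessapprox\theta\delta$.* First,
$$W_1^{(2)}-W_2^{(2)}=(V_1-V_2)G_\infty V_1+V_2G_\infty(V_1-V_2)-W_1^{(3)}+W_2^{(3)}.$$
By (11), (15) and Lemma 2(b), each term has rows or columns that are $O(T\alpha\delta)$ in $L^2$. So each has size $\lessapprox\theta\delta$.

Next consider $\mathcal B_\lambda\omega W_1$. Since $-\zeta\cdot\zeta'/T=d-ik\cdot\zeta/T$, formula (7) gives
$$W_1=\rho_1d+(Tc_1-W_1^{(2)})+\sum_j\partial_jY_j,\qquad Y=i(T\hat b_1-\hat\rho_1\zeta),\quad\|Y\|_T\lesssim T\alpha.$$
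By (16), the first term contributes $\lessapprox\alpha/T$, which is at most $\theta\delta$ because $M\le T^{2-\beta}$. The second has norm $O(T\alpha^2)$ and contributes $\lessapprox\theta\alpha/T\le\theta\delta$. For the third, write
$$\mathcal B_\lambda\omega\,\partial Y=\partial(\mathcal B_\lambda\omega Y)-(\partial\mathcal B_\lambda)\omega Y.$$
The last term has size $\lessapprox\theta(\lambda/T)\lambda^{1-\beta}/T\lesssim\theta\delta$. Moreover,
$$[\mathcal B_\lambda\omega Y]_{M_\lambda^+}\lessapprox\frac{\lambda^{1-\beta}}T\cdot\frac{T\alpha}{M_\lambda^+}=\theta\delta,$$
so Lemma 1(c) handles the other term. The operator $W_2\omega\mathcal B_\lambda$ is treated symmetrically, using $-\zeta\cdot\zeta'/T=d'+ik\cdot\zeta'/T$.

By (12), it follows that $[\widetilde E-E_0]_M\lessapprox\theta\delta$ and $[\widetilde E]_M\lessapprox\delta$.

*Step 4: singular values.* Let $T^{8\nu}\sigma^2\le t\le1$. Choose $M$ so that $\theta=\sigma^{1/2}t^{-1/4}$. Then $M$ is in the range of Section 5, and $M\epsilon t^{-1/2}=\theta\le T^{-2\nu}$. Lemma 3 gives $\mu_{t/2}(\partial\mathcal D)\lesssim T^{-10}$.

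By Lemma 1(a), the term $l=m=0$ of $\partial\mathcal D$ differs from $\partial Q$ by $\lessapprox\theta\delta$ in $\|\cdot\|_{(2)}$.

Expand the other terms by Leibniz's rule. Write $G_{\rm near}=P^+P$ to the left of the differentiated factor and $G_{\rm near}=PP^+$ to its right. Each term becomes a product of one factor $S_1^*(\partial X)S_2$ and $l+m$ factors of the types in Lemma 1(b). For any fixed $c_1>0$, its value $\mu_{c_1t}$ is therefore
$$\lessapprox\delta t^{-1/2}(M\epsilon t^{-1/2})^{l+m}\le\theta\delta t^{-1/2}.$$
We conclude that $\mu_t(\partial Q)\lessapprox\sigma^{1/2}\delta t^{-3/4}$.

For $t<T^{8\nu}\sigma^2$, Step 2 and Lemma 1(a) give $\mu_t(\partial Q)\lessapprox\delta t^{-1/2}$. For $1\le t\le T^\nu$, use monotonicity. Integrating $\mu_t^{4/3}$ proves the proposition, since $\nu$ is arbitrary. ∎

## 7. Averaging over Möbius transformations

For a fixed coordinate system, almost low rank does not imply spatial sparsity: a single plane wave gives an operator of low average rank. Möbius maps remove this obstruction.

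Fix a real radial $\mathfrak b\in C_c^\infty(\mathbb R^n\setminus\{0\})$. For real $\phi$ supported in $2B_0$, let $Z_v(\phi)$ be the self-adjoint operator on $L^2(\Sigma)$ with kernel
$$T\,\mathfrak b(k/T)\int\phi(x)e^{-ik\cdot\kappa_v(x)}dx.$$
In this section, $\mathbb E$ and the norms $\|\cdot\|_{(r)}$ also include the mean over $|v|\le v_0$.

**Proposition 5.** $\|Z(\phi)\|_{(4)}\lessapprox\|\phi\|_4$.

We use the local form of the Asada–Fujiwara theorem [AF]. Let $\Phi(w,z,y)$ be real and smooth, with $w,z\in\mathbb R^m$ and $y\in\mathbb R^l$. Let $a\in C_c^\infty$. Suppose that $\partial_{(w,y)}\partial_{(z,y)}\Phi$ is invertible at every point of $\operatorname{supp}a$ where $\partial_y\Phi=0$. Then, for $\lambda\ge1$,
$$\Big\|\iint e^{i\lambda\Phi}a\,f(z)\,dz\,dy\Big\|_{L^2(dw)}\lesssim\lambda^{-(m+l)/2}\|f\|_2.\tag{17}$$
The bound is locally uniform in additional parameters.

*Proof of Proposition 5.* Fix a large integer $K$. Let $I$ be a cube of side $r$, where $1/T\le r\le r_0(K)$. Let $\phi_1,\phi_2$ be supported in subcubes of $I$ at distance at least $r/K$. We claim that
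$$\|Z(\phi_1)Z(\phi_2)\|_{(2)}^2\le C_Kr^{-n}\|\phi_1\|_2^2\|\phi_2\|_2^2.\tag{18}$$

*Rescaling.* Let $x_0$ be the centre of $I$. Comparing values and derivatives at $x=0$, and poles, gives
$$\kappa_v(x_0+rx)=\kappa_v(x_0)+rD\kappa_v(x_0)\,\kappa_{\tilde v}(x),\qquad\tilde v=r\kappa_{x_0}(v).$$
The translation only conjugates $Z$ by a unitary. Absorb the conformal matrix $D\kappa_v(x_0)$ into $A$ and the frequencies, and divide these by $T$. This has bounded Jacobian apart from the powers of $T$. It changes $\mathfrak b$ by a bounded dilation depending on $v$. Expanding the dilated $\mathfrak b$ in a Fourier series removes that dependence.

Rename $\tilde v$ as $v$. It now ranges over $|v|\lesssim r$, with density $O(r^{-n})$. The kernel of the product at $(\xi_1,\xi_2)$ is $T^2Nr^{2n}$ times an oscillatory integral of the rescaled $\phi_1(x)\phi_2(y)$ over $x$, $y$ and $\xi\in\Sigma$. Its large parameter is $Tr$, and its phase is
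$$\Phi=-k_1\cdot\kappa_v(x)+k_2\cdot\kappa_v(y),\qquad k_j=\xi_j-\xi.$$
On the support, $|k_j|\asymp1$ and $|x-y|\gtrsim1/K$.

*Nondegeneracy at $v=0$.* The phase is stationary in $\xi$ exactly when $z=x-y$ lies in the plane $\Pi=\operatorname{span}(A,\xi)$. Fix such a point. We show that the differential of $(\partial_x\Phi,\partial_y\Phi,\partial_\xi\Phi)$ is onto when $x,y$ are fixed, $A,\xi,\xi_1,\xi_2$ vary, and $v$ varies *only in $\Pi$*.

The component $\partial_\xi\Phi$ is the projection of $z$ onto $\Pi^\perp$. Since $z\ne0$, rotating $A,\xi,\xi_1,\xi_2$ together varies it arbitrarily. It remains to vary $(\partial_x\Phi,\partial_y\Phi)$ while keeping $\partial_\xi\Phi=0$.

Use the inverted coordinates $u_j=k_j/|k_j|^2$. The inversions of $-\partial_x\Phi$ and $\partial_y\Phi$ are
$$U_1=D\kappa_v(x)^{-1}u_1,\qquad U_2=D\kappa_v(y)^{-1}u_2.$$
The condition $\xi_j\in\Sigma$ says that the $\Pi$-component of $u_j$ is $u_0=-\xi/(2|A|^2)$. So with $\Pi$ fixed and $v=0$, we can freely vary both $\Pi^\perp$-components and the common $\Pi$-component $u_0$. Only the difference of the two $\Pi$-components is missing.

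The first-order variation of $\kappa_v$ is the field $2(v\cdot x)x-|x|^2v$. Changing the origin alters this field by an infinitesimal similarity, which can be absorbed as above. So we may assume $x=-y=z/2$. Then $\kappa_v(x)-\kappa_v(y)$ is unchanged to first order, while $U_1$ and $U_2$ change by $-\mathsf Lu_1$ and $\mathsf Lu_2$, where
$$\mathsf Lu=(v\cdot z)u+(v\cdot u)z-(z\cdot u)v.$$
Identify $\Pi$ with $\mathbb C$ and take $v\in\Pi$. The $\Pi$-component of $\mathsf Lu_j$ is then $\bar vzu_0$. The missing difference changes by $2\bar vzu_0$, which takes every value in $\Pi$. This proves surjectivity.

*Proof of (18).* If $r_0$ is small, compactness and a partition of unity reduce us to neighbourhoods of the points just considered; the nonstationary part decays rapidly in $Tr$. The $\xi$-columns of the differential are independent, because $\partial_x\partial_\xi\Phi$ has rank $n-2$. So we can select $2n$ coordinates among $(A,\xi_1,\xi_2,v_\Pi)$ for which (17) applies, with $m=2n$ and $l=n-2$.

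Freeze the other coordinates. These include $v_{\Pi^\perp}$, whose range has measure $O(r^{n-2})$. Against the density $O(r^{-n})$, this leaves a factor $r^{-2}$. The left side of (18) is therefore at most a constant times
$$N^{-1}N^2\,(T^2Nr^{2n})^2\,r^{-2}\,(Tr)^{2-3n}\,r^{-2n}\|\phi_1\|_2^2\|\phi_2\|_2^2=r^{-n}\|\phi_1\|_2^2\|\phi_2\|_2^2 .$$

*From bilinear to linear.* We use a broad–narrow argument as in [BG]. Write $Z_I=Z(\phi\mathbf 1_I)$. Split $I$ into $K^n$ children $J$ and expand $\operatorname{tr}Z_I^4$. The terms in which all consecutive children touch contribute at most $C_n\sum_J\|Z_J\|_{(4)}^4$. Every other term contains a consecutive separated pair $J_1,J_2$, and is at most
$$K^{4n}\|Z_{J_1}Z_{J_2}\|_{(2)}^2+K^{-4n}\max_J\|Z_J\|_{(4)}^4.$$
By (18) and Hölder's inequality,
$$\|Z_I\|_{(4)}^4\le(C_n+1)\sum_J\|Z_J\|_{(4)}^4+C_K\int_I|\phi|^4.$$
When $r\le1/T$, the pointwise bound on the kernel gives $\|Z_I\|_{(4)}^4\lesssim N^{-1}(NT\int_I|\phi|)^4\lesssim\int_I|\phi|^4$.

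Iterate, starting from finitely many cubes of side $r_0$. The total loss is $O_K\big((C_n+1)^{\log T/\log K}\big)$, and $K$ is arbitrary. ∎

## 8. The difference is smoother than the conductivities

**Proposition 6.** *We have $g\in H^1$. Moreover $\|g_\lambda\|_{q'}\lesssim\lambda^{s-2-c_2}$ for some $c_2>0$, where $q'=q/(q-1)$.*

*Proof.* Suppose $g\in H^\beta$, with $\beta$ as in Proposition 4. Let $Q_v$ and $F_v$ belong to the pair $(h_{1,v},h_{2,v})$. By (11) and (14), on frequencies $|k|\lesssim T$ we have
$$F_v=\Delta(g\circ\kappa_v^{-1})+O_{L^2}(T^2\epsilon\alpha).$$
Choose $\mathfrak b$ supported in $0<|k|<2$, with $|k|^2\mathfrak w(k)\mathfrak b(k)=1$ for $1/16\le|k|\le1$.

Let $\psi$ be real with $\|\psi\|_4\le1$, and put $\phi=\chi_0\psi_{T/4}$. By nonstationary phase, $\int\phi\,e^{-ik\cdot\kappa_v}dx$ decays rapidly outside $T/16\le|k|\le T$. So (6) and Plancherel's theorem give, for each $v$,
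$$\Big|\int g\phi\Big|\lesssim\Big|N^{-1}\mathbb E\operatorname{tr}\Big(Z_v(\phi)\sum_j\partial_j^2Q_v\Big)\Big|+\epsilon\alpha .$$
Average over $v$, and note that $\partial$ is bounded in $\|\cdot\|_{(4/3)}$. Hölder's inequality, Propositions 4 and 5, and (2) give
$$\|g_{T/4}\|_{4/3}\lessapprox\sigma^{1/2}T^{-\beta}.\tag{19}$$

Interpolate this with $\|g_{T/4}\|_p\lesssim\epsilon$. With $a=(\frac12-\frac1p)/(\frac34-\frac1p)\in(0,1)$, we obtain
$$\|g_{T/4}\|_2\lessapprox T^{-a\beta-(1-a)\beta_*}.$$
Start at $\beta=0$ and iterate. Since $\beta_*>1$, we reach $g\in H^1$. If $p>4$, we reach every $\beta<\beta_*$.

If $p\le4$, interpolate (19) at $\beta=1$ with the $L^2$ bound. This gives $T^{2-s}\|g_{T/4}\|_{q'}\lessapprox T\epsilon\sigma^{1-2/p}$. If $p>4$, then (19) gives $T^{2-s}\|g_{T/4}\|_{q'}\lessapprox(T\epsilon\sigma^{3/4-1/p})^2$. By (1), both bounds are negative powers of $T$. ∎

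Put $h_+=h_1+h_2$. For $s_1<s$ close to $s$, we now have $\nabla g\in W^{1-s_1,q'}$, and $\nabla h_+$ lies in the dual space. This defines the distribution $\nabla h_+\cdot\nabla g$.

## 9. The limiting equation

**Proposition 7.** $\Delta g+\nabla h_+\cdot\nabla g=0$.

*Proof.* Take $\beta=1$, $\mathcal B=0$ and $M=T^{1+\nu}\alpha$. Then $\widetilde E=\widetilde W_1-\widetilde W_2$. In this proof $\lessapprox$ also allows a factor $T^{C\nu}$, with $C$ absolute, and $\nu$ is small compared with $\beta_*-1$.

*Step 1: reduction to the quadratic term.* Put $G^\sharp=G_\infty+G_{\rm far}$. By (8), Lemma 1(a) and the boundedness of $\mathcal G$,
$$\|\mathcal JG^\sharp XS\|_{(2)}+\|S^*XG^\sharp\mathcal J^\dagger\|_{(2)}\lessapprox\begin{cases}\epsilon,&X=V_j\text{ or }V_j^{\rm lin},\\1/T,&X=V_1-V_2.\end{cases}\tag{20}$$
Expand $\widetilde W=W-WG_{\rm far}W+WG_{\rm far}\widetilde WG_{\rm far}W$. Lemmas 1(a) and 2 give
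$$\|S_1^*(\widetilde W-V+VG^\sharp V)S_2\|_{(1)}\lessapprox T\epsilon^2\alpha=\epsilon\sigma\le T^{-\beta_*}.\tag{21}$$

The operators $S$ map boundedly into $L^2$ of a fixed ball, by the trace theorem on $\Sigma$ and its parallel spheres. Splitting a compactly supported $f$ at height $\|f\|_pt^{-1/p}$ therefore gives $\mu_t(fS)\lessapprox\|f\|_pt^{-1/p}$.

Let
$$X=(V_1-V_2)-(V_1-V_2)G^\sharp V_1-V_2G^\sharp(V_1-V_2).$$
For the last two terms, combine (20) with the preceding bound for $f=\mathsf m_j$. For the first term, use (8) on the $\rho$ and $b$ parts, and write $c_1-c_2$ as a product of functions that are $O(\epsilon)$ in $L^p$ and $O(1/T)$ in $L^2$. We obtain
$$\mu_t(S_1^*XS_2)\lessapprox\epsilon t^{-1/2-1/p}\qquad(t\le T^\nu).\tag{22}$$

Each term of $\mathcal D$ with $l+m\ge1$ is a product of some $S_1^*\widetilde ES_2$ and at least one factor from Lemma 1(b). So Lemma 3 gives, for some $c_1>0$,
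$$\mu_t(\mathcal E^*\widetilde E\mathcal E)\lessapprox\min(1,\sigma t^{-1/2})\sum_{S_1,S_2}\mu_{c_1t}(S_1^*\widetilde ES_2)+T^{-10}.$$
For $t\le T^{6\nu}\sigma^2$ this inequality is trivial. Integrating it, and using (21) and (22), gives
$$\|\mathcal E^*\widetilde E\mathcal E\|_{(1)}\lessapprox\epsilon\sigma^{1-2/p}=T^{-\beta_*}.$$

In the quadratic terms, replacing $V_j$ by $V_j^{\rm lin}$ costs $\lessapprox T\epsilon^2\alpha$ in trace norm, by (11) and (20). Then replacing $G^\sharp$ by $1/d=G^\sharp+G_{\rm near}$ costs $\lessapprox M\epsilon^2$, by (8) and Lemma 1(b). Since $\beta_*>1$,
$$T\big\|\mathcal E^*\big(V_1-V_2-V_1^{\rm lin}d^{-1}V_1^{\rm lin}+V_2^{\rm lin}d^{-1}V_2^{\rm lin}\big)\mathcal E\big\|_{(1)}\to0.\tag{23}$$

*Step 2: averaging the quadratic term.* Including the factor $T$, the kernel in (23) is $\hat F(k)-Y(k,\zeta)$, where
$$Y=\int\big[\hat g(k-\eta)\hat h_1(\eta)+\hat h_2(k-\eta)\hat g(\eta)\big]\frac{\ell(\eta,\zeta)\,\ell(k-\eta,-\zeta')}{|\eta|^2-2i\zeta\cdot\eta}\,d\eta,$$
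$$\ell(\eta,\zeta)=|\eta|^2\varphi^*(\eta/T)+2i\zeta\cdot\eta\,(1-\varphi^*(\eta/T)),\qquad\varphi^*=(2\pi)^n\hat\varphi.$$
The function $\ell$ is affine in $\zeta/T$. Its coefficients are symbols of order two in $\eta$, uniformly in $T$.

By Schur's test, a bounded kernel supported in $|k|\le R_1$ defines a uniformly bounded operator on $L^2(\Sigma)$. So by (23) and (6), the conditional mean of $|\hat F-Y|$ given $k$ tends to zero in $L^1_{\rm loc}(dk)$.

For $k\neq0$, choose an orthonormal pair $e_1,e_2\perp k$ uniformly, and put $\mathbf e=e_1+ie_2$. Set
$$\zeta=-\tfrac i2k+T\big(w\mathbf e+\tau w^{-1}\bar{\mathbf e}\big),\qquad\tau=|k|^2/(16T^2),$$
where $w\in\mathbb C$ has a smooth radial density supported in $5/4<|w|<7/4$. Both $\zeta$ and $\zeta'$ are null. This law is invariant under $O(k^\perp)$, and $|A|$ has density $O(1/T)$. So it is dominated by a constant times the conditional law. Let $\overline Y(k)$ be the mean of $Y$ under it. Then $\hat F-\overline Y\to0$ in $L^1_{\rm loc}$.

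We show that $\overline Y\to0$ locally uniformly. Fix $\mathbf e$. The $w$-mean of $\big||\eta|^2-2i\zeta\cdot\eta\big|^{-1}$ is $O(T^{-1}|\mathbf e\cdot\eta|^{-1})$. So any bounded range of $\eta$ contributes $O(1/T)$.

For $|\eta|\gg1+|k|$, the denominator equals $\eta\cdot(\eta-k)\,(1-2izw_1)$, where
$$z=\frac{T\,\mathbf e\cdot\eta}{\eta\cdot(\eta-k)},\qquad w_1=w+\frac{\tau\bar z}{zw}.$$
Change variables from $w$ to $w_1$. The mean of $(1-2izw_1)^{-1}$ against a smooth weight becomes $1/(2iz)$ times the Cauchy transform of a smooth function, evaluated at $1/(2iz)$. That function depends smoothly on $\arg z$. So the $j$-th derivatives of the mean in $z$ are $O(|z|^{-j})$.

Use coordinates beginning with $e_1,e_2$. Applying the operators $\eta_i\partial_{\eta_i}$ repeatedly to $z$ gives $O(|z|)$. Hence the averaged multiplier is $|\eta|^2$ times a Marcinkiewicz multiplier, uniformly in $T$. By Proposition 6, the range $|\eta|\ge\lambda_0$ contributes
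$$\lesssim\sum_{\lambda\gtrsim\lambda_0}\lambda^2\,\lambda^{s-2-c_2}\,\lambda^{-s}\lesssim\lambda_0^{-c_2}.$$
Thus $\overline Y\to0$, and so $\hat F\to0$ in $L^1_{\rm loc}$.

*Step 3: the limit of $F$.* By (11), $\rho_j\to0$ in $L^2$ and $\|Tb_j-\nabla H_j\|_2\lesssim\sigma\to0$. Also $\|T^2c_j-|\nabla H_j|^2\|_1\lesssim\sigma T\epsilon\to0$. Mollification converges in $W^{1-s_1,q'}$ and in its dual. So by (14), $\hat F$ converges pointwise to the Fourier transform of $\Delta g+\nabla h_+\cdot\nabla g$, which must vanish. ∎

## 10. Proof of the Theorem

Let $g^{(m)}$ and $h^{(m)}$ be mollifications of $g$ and $h_+$. Put $\psi_m=g^{(m)}e^{h^{(m)}}\in C_c^\infty$. Write $\delta_y$ for the difference operator with step $y$.

The functions $\psi_m$ are uniformly bounded, and $\|\delta_y\psi_m\|_q\lesssim|y|^s$. Since $2q/(q-2)\ge q$, we get, for $|y|\le1$ and $c_2$ small,
$$\|\delta_y(\psi_m\nabla g)\|_{q'}\lesssim\|\delta_y\nabla g\|_{q'}+\|\delta_y\psi_m\|_{2q/(q-2)}\|\nabla g\|_2\lesssim|y|^{1-s+c_2}+|y|^{sq/2-s}.$$
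Both exponents exceed $1-s$, because $sq>2$. So $\psi_m\nabla g$ is bounded in $W^{1-s_1,q'}$ for $s_1<s$ close to $s$. It follows that
$$\langle\nabla(h_+-h^{(m)}),\psi_m\nabla g\rangle\to0.$$
Testing Proposition 7 with $\psi_m$ therefore gives
$$0=\int\nabla g\cdot\big(\nabla\psi_m-\psi_m\nabla h^{(m)}\big)+o(1)=\int e^{h^{(m)}}\nabla g\cdot\nabla g^{(m)}+o(1).$$
Since $g\in H^1$, the right side tends to $\int e^{h_+}|\nabla g|^2$. So $g$ is constant. It has compact support, hence $g=0$ and $\gamma_1=\gamma_2$. ∎
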